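\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem-intro}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{problem}[equation]{Problem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fC}{\mathfrak C}
\newcommand{\sA}{\mathsf A}
\newcommand{\bW}{\mathbb W}
\newcommand{\bV}{\mathbb V}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\colim}{colim}

\title{\large\bf Instantons and Arbitrary Three-Manifolds}
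\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Daemi and Miller Eismeier proved that the equivariant instanton homology groups $I^\bullet(Y;R)$ are invariants of rational homology spheres. Their groups are functorial for negative-definite cobordisms when $R$ is a PID, and for all cobordisms when $R$ is a field of characteristic different from two.

We remove these restrictions. We define $I^\bullet(Y;R)$ for every closed, connected, oriented 3-manifold and every commutative ring, and make it a functor for all connected cobordisms. The exact triangle relating the three flavors is shown to be a triangle of modules for every $R$, and $I^-$ is identified with a direct limit of Floer's irreducible groups.

The proof uses no obstructed gluing theory. We lower the indices of all reducible critical points, including the central ones, by a sequence of bifurcations, each of which preserves equivariant homology. Far enough along this sequence, a given cobordism has no reducible instantons in the moduli spaces which define its map.
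\end{abstract}

\tableofcontents

\section{Introduction}

Floer constructed instanton homology \cite{Fl} for integer homology spheres, where the trivial connection is the only reducible flat connection. Other 3-manifolds have more reducibles, and one is led to the $SO(3)$-equivariant Morse theory of the Chern--Simons functional on framed connections. Austin and Braam \cite{AB} began this theory with real coefficients, and Miller Eismeier \cite{M} developed it over a PID. In both cases the groups depended a priori on a class of perturbations. Daemi and Miller Eismeier \cite[Theorem 1]{DME} proved that they are topological invariants when $b_1(Y)=0$, and asked for an extension to positive first Betti number \cite[Problem 1.2]{DME}. Our first theorem provides it.

\begin{theorem-intro}\label{intro:main}
Let $R$ be a commutative ring and $Y$ a closed, connected, oriented 3-manifold. There are $\Z/8$-graded $H^{-*}(BSO(3);R)$-modules
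\[I^+(Y;R),\qquad I^-(Y;R),\qquad I^\infty(Y;R),\]
which depend only on the oriented homeomorphism type of $Y$, and an exact triangle
\[\cdots\xrightarrow{[-4]}I^+(Y;R)\xrightarrow{[3]}I^-(Y;R)\to I^\infty(Y;R)\xrightarrow{[-4]}\cdots\]
in which all three maps are module homomorphisms. If $b_1(Y)=0$ and $R$ is a PID, these are the modules and the triangle of \cite{DME}.
\end{theorem-intro}

Theorem \ref{thm:general} gives the same result for every $U(2)$-bundle. Even for rational homology spheres, the module property of the whole triangle was previously established only when $2$ is zero or a unit in $R$.

When $b_1(Y)>0$, the flat abelian connections form tori, and flow lines inside these tori can be obstructed. Austin and Braam chose special perturbations to construct a complex when the torsion of $H_1(Y)$ has exponent two. In general, small perturbations meet a topological obstruction once $b_1(Y)\geq3$; see the introduction of \cite{M}. Our perturbations have small gradient but large Hessian, and this is how they avoid it.

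The construction produces a sequence of perturbations $\pi_j$ which we call a \emph{tower}. Each has a Floer group $I_*(Y,\pi_j;R)$ generated by irreducible critical points. These groups change with $j$, but their limit is an invariant.

\begin{theorem-intro}\label{intro:limit}
For every $Y$, $R$ and tower $(\pi_j)$, we have $I^-_{*+3}(Y;R)\cong\colim_jI_*(Y,\pi_j;R)$.
\end{theorem-intro}

\subsection*{Functoriality of the invariants}

Let $\mathsf{Cob}_{3+1}$ be the category of based, closed, connected, oriented 3-manifolds. A morphism is a connected oriented cobordism with a homology orientation and a path joining the basepoints, up to diffeomorphism.

\begin{theorem-intro}\label{intro:functor}
For every commutative ring $R$, the modules and exact triangle of Theorem \ref{intro:main} are functorial on $\mathsf{Cob}_{3+1}$. On negative-definite cobordisms between rational homology spheres, the maps agree with those of \cite[Theorem 3]{DME}.
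\end{theorem-intro}

This solves \cite[Problem 1.1]{DME}, which asks for the case of rational homology spheres and PIDs. The closest later work is that of Daemi, Liu and Miller Eismeier \cite{DLM}. They use a central version of the suspension of \cite{DME} to construct maps for cobordisms with $b^+>0$ between rational homology spheres, with applications to the mod $2$ theory. Such maps are also used in \cite[Theorem 2.9]{GM}, where no composition law is asserted.

Several ingredients have precedents. The idea of making a cobordism unobstructed by changing the perturbations on its ends comes from \cite{DME}, and our bifurcations are geometric counterparts of the suspensions of \cite{DME,DLM}. In finite dimensions, $C^1$-small modifications near critical orbits are used to obtain equivariant transversality in \cite{BL,BHN}. Bifurcations of holonomy-perturbed flat connections are studied in \cite{BZ}. Theorem \ref{intro:limit} is analogous to Fr{\o}yshov's construction of monopole Floer homology as a limit over chambers \cite{Fr}.

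\subsection*{Future directions}

We compute $I^\bullet$ from regular perturbations which satisfy certain index inequalities; we call these \emph{ordered}. They include all the regular perturbations of \cite{DME}. We leave two comparisons open.

\begin{problem}
Show that a regular perturbation which is not ordered also computes $I^\bullet$.
\end{problem}

\begin{problem}
Over a field of characteristic different from two, compare our maps with those defined by blowing up in \cite[Section 6.3]{DME}.
\end{problem}

\section{An overview of the article}\label{sec:overview}

\subsection*{Review of equivariant instanton homology}

We use the notation of \cite{DME}, and put $G=SO(3)$. An oriented 1-cycle $w\subset Y$ determines a $U(2)$-bundle $E$. Let $\mathcal A$ be the space of connections on $E$ with a fixed determinant, $\mathcal B$ its quotient by the determinant-one gauge group, and $\wt{\mathcal B}$ the $G$-space of framed connections. A connection is \emph{irreducible}, \emph{abelian} or \emph{central} according as its stabilizer $\Gamma_A$ is $\{\pm1\}$, $U(1)$ or $SU(2)$. Its orbit in $\wt{\mathcal B}$ is then $G$, $S^2$ or a point.

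Write $\cL_\pi=CS+\pi$ for a perturbed Chern--Simons functional and $\fC_\pi$ for its set of critical orbits. A regular perturbation defines a complex
\[\wt C(Y,w,\pi)=\bigoplus_{\gamma\in\fC_\pi}C_*(\gamma),\]
whose differential is the boundary operator plus the fiber products with moduli spaces of trajectories. Here $C_*(\gamma)$ is the truncated geometric chain complex of \cite[Appendix A]{DME}, taken over $\Z$ and tensored with $R$. It is free, lies in degrees $0,\dots,\dim\gamma$, and computes $H_*(\gamma;R)$. The complex $\wt C$ is a dg-module over $\sA=C_*(G)$.

The $\Z$-graded cover of $\wt C$ has a periodic filtration $F_p$ by the value of $\cL_\pi$. The bar, cobar and Tate constructions $C^+,C^-,C^\infty$ give
\begin{equation}\label{eq:completion}
I^\bullet(Y,w,\pi)=H\Big(\lim_{q\to-\infty}\colim_{p\to\infty}C^\bullet(F_p/F_q)\Big)
\end{equation}
and the exact triangle \cite{M,Hel}. We let $I^\bullet$ include $\wt I=H(\wt C)$. Any commensurate filtration, such as the index filtration of \cite{DME}, gives the same groups. Equivariant chain maps act on $I^\bullet$ compatibly with all of this structure, and equivariantly homotopic maps act in the same way.

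\begin{lemma}\label{lem:gr}
An equivariant filtered chain map which is a quasi-isomorphism on associated graded complexes induces isomorphisms on all $I^\bullet$.
\end{lemma}

\begin{proof}
On each $F_p/F_q$, its cone is a bounded acyclic complex of free modules, so is contractible over $R$. Filtering by word length shows that $C^\bullet$ of this cone is acyclic. The colimit in \eqref{eq:completion} is exact, and the inverse system has surjective maps.
\end{proof}

\subsection*{Results of this article}

Let $\mathsf{Cob}^{\rm all}_{3+1}$ be the category of based pairs $(Y,w)$, with no condition on $Y$ or $w$. A morphism is a morphism $W$ of $\mathsf{Cob}_{3+1}$ together with an oriented surface $c\subset W$ joining the 1-cycles. It contains the category $\mathsf{Cob}^{w,-}_{3+1}$ of \cite[Definition 2.11]{DME}. There each pair has $b_1(Y)=0$ or is admissible, and each morphism has $b^+(W)=0$ or supports no central connection.

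\begin{theorem}\label{thm:general}
For every commutative ring $R$ there are functors $I^+,I^-,I^\infty$ from $\mathsf{Cob}^{\rm all}_{3+1}$ to relatively $\Z/8$-graded $H^{-*}(BG;R)$-modules, related by a natural exact triangle of modules. There is also a functor $\wt I$ to $H_*(G;R)$-modules. The gradings are absolute when $w=\varnothing$. For a PID, the functors $I^+,I^-,I^\infty$ restrict on $\mathsf{Cob}^{w,-}_{3+1}$ to those of \cite[Theorem 2.12(i)]{DME}.
\end{theorem}

Theorems \ref{intro:main} and \ref{intro:functor} are the case of trivial bundles, since homeomorphic 3-manifolds are diffeomorphic.

\subsection*{Organization and strategy}

Section \ref{sec:moduli} sets up the analysis. The compactness, gluing and orientation theory of \emph{regular} moduli spaces is taken from the literature, in the form of Theorem \ref{thm:package}. Our work is to arrange that only regular moduli spaces occur.

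In Section \ref{sec:bif} we bifurcate one reducible critical orbit, lowering its index. If the orbit is suitably chosen, the continuation map is defined by regular moduli spaces, and we prove that it is an isomorphism on $I^\bullet$. Repeating this produces a tower, along which the indices of all reducibles tend to $-\infty$.

In Section \ref{sec:functor} we attach a long piece of a tower to the outgoing end of a cobordism. All reducible instantons then have large index, and invariance and functoriality follow together. Section \ref{sec:irr} proves Theorem \ref{intro:limit}, and Appendix \ref{app} treats the module structure of the triangle.

\section{Moduli spaces of instantons}\label{sec:moduli}

\subsection{Perturbations}

Fix $(Y,w)$ and a metric. Normalize $CS$ so that its downward $L^2$ gradient flow is the ASD equation in temporal gauge. Put $K_A=\ker d_A^*\subset\Omega^1(\operatorname{ad}E)$, and write $K_A=K_A^0\oplus K_A^\nu$, where $K_A^0$ is the subspace fixed by $\Gamma_A$.

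Let $U\subset Y$ be a closed ball. A \emph{loop of $U$} is a smooth map $\Psi:[0,1]\times U\to Y$ such that each $\Psi_\tau$ is an immersion and $\Psi_0=\Psi_1$ is the inclusion. Every loop in $Y$ extends to a loop of a small ball. Given loops $\Psi^0,\dots,\Psi^m$, a connection has holonomies $g_0,\dots,g_m$, which are sections of $U(E)$ over $U$. A \emph{holonomy function} is
\[p(A)=\int_U\psi(g_0,\dots,g_m)\,\mu,\]
where $\psi$ is smooth and invariant under simultaneous conjugation, and $\mu$ is a smooth density supported in the interior of $U$. The usual cylinder functions are examples, with $U$ a thickening of the base disc. As in \cite{T}, we allow compositions: an \emph{elementary perturbation} is a smooth function of finitely many holonomy functions.

\begin{lemma}\label{lem:tame}
An elementary perturbation $\pi$ is bounded, $\nabla\pi$ is bounded in $L^\infty$, and
\[\|D^l\nabla\pi(a_1,\dots,a_l)\|_{L^p}\le C_l\prod\|a_i\|_{L^{p_i}}\qquad\text{when }\textstyle\sum1/p_i=1/p.\]
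Over $Y$ or a compact cylinder, $\nabla\pi$ is a smooth map of each Sobolev space $L^p_k\subset C^0$ to itself, bounded on bounded sets. For $p=2$ its derivative extends to $L^2_j$, $0\le j\le k$.
\end{lemma}

\begin{proof}
The gradient of a holonomy function is an integral over $\tau$ of pushforwards by the maps $\Psi^j_\tau$. The sections being pushed forward are compactly supported and are smooth functions of parallel transports. The higher derivatives are iterated integrals of the same kind, containing pullbacks of the $a_i$. Pullback and pushforward by these local diffeomorphisms are bounded on all Sobolev spaces, and parallel transport is unitary. The claims follow from H\"older's inequality, Sobolev multiplication and the chain rule.
\end{proof}

These are the properties of cylinder functions on which the analysis rests; compare \cite[Section 3.2]{KM2}. As usual, a \emph{perturbation} is a series of elementary perturbations for which all the estimates are summable. A fixed sequence of elementary perturbations spans a Banach space of such series.

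We need non-negative perturbations with prescribed Hessians. A \emph{square} at a reducible connection $A$ is a finite sum of functions $\int_U|P|^2\mu$ with $\mu\ge0$, where
\[P=\sum_jc_j(g_0)\,(g_0g_jg_0^{-1}g_j^{-1}-1)\quad\text{if $A$ is abelian},\qquad P=\sum_jc_j(\operatorname{Ad}g_j-1)\quad\text{if $A$ is central}.\]
The $c_j$ are complex polynomials in the first case and real numbers in the second. A square vanishes at $A$, and in the first case it vanishes at every reducible. Its Hessian at $A$ is positive semidefinite and is zero on $K_A^0$.

\begin{lemma}\label{lem:plenty}
Let $A$ be a smooth connection.
\begin{enumerate}
\item[(i)] Holonomy functions separate the points of $\mathcal B$, and their differentials separate the smooth elements of $K_A^0$.
\item[(ii)] Suppose $A$ is reducible and $V\subset K_A^\nu$ is a finite-dimensional invariant space of smooth forms. The Hessians of squares span the invariant quadratic forms on $V$, and one of them is positive definite on $V$.
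\item[(iii)] For reducible $A$, the common kernel of the Hessians of all squares in the $L^2$ completion of $K_A^\nu$ is finite-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
A connection is determined up to gauge by its holonomies at a point $y$. Likewise, a smooth 1-form is $d_A$-exact if it varies these holonomies by an infinitesimal conjugation. Letting $\mu$ concentrate at $y$ proves (i).

Suppose $A$ is abelian, with $E=L_1\oplus L_2$. Then $K_A^\nu$ consists of the coclosed 1-forms with values in $L=L_1\otimes L_2^{-1}$. For a loop $\ell$, let $T_\ell x$ be the integral of $x$ along $\ell$, transported to the basepoint, and put $k_\ell=\operatorname{Hol}_\ell(L)^{-1}-1$. The derivative of the commutator of the holonomies along $\ell_0$ and $\ell$ is off-diagonal. Its entry is a unit multiple of
\begin{equation}\label{eq:comm}
k_{\ell_0}T_\ell x-k_\ell T_{\ell_0}x.
\end{equation}
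As $A$ is not central, through each point there is a loop $\ell_0$ with $k_{\ell_0}\ne0$. If \eqref{eq:comm} vanishes for all $\ell$, then $x$ is exact and so is zero. Hence these complex linear functionals span $V^*$. The polynomials $c_j$ supply arbitrary complex coefficients, since $g_0$ has distinct eigenvalues. Concentrating $\mu$, we see that $|z|^2$ is a limit of Hessians of squares for every $z\in V^*$. This proves (ii).

For (iii), let $x$ be in the common kernel. Then \eqref{eq:comm} vanishes almost everywhere on $U$ for every pair of loops of $U$. Choose $U$ and $\ell_0$ so that $k_{\ell_0}$ is nowhere zero. Let $\ell$ translate $U$ around a coordinate square of side $r$. Then $|k_\ell|\le Cr^2$ and $\|T_{\ell_0}x\|_{L^2}\le C\|x\|_{L^2}$. Moreover $r^{-2}T_\ell x$ converges as a distribution to a component of $d_Ax$ as $r\to0$. Covering $Y$ by finitely many such balls gives $\|d_Ax\|_{L^2}\le C\|x\|_{L^2}$. Since $d_A^*x=0$, the unit ball of the common kernel is compact.

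If $A$ is central, then $K_A^\nu=\ker d^*\otimes\mathfrak{su}(2)$. The same arguments apply with the periods $T_\ell x$ in place of \eqref{eq:comm}.
\end{proof}

\subsection{Linear analysis on 3-manifolds}

We call $\pi$ \emph{nondegenerate} if the Hessian of $\cL_\pi$ on $K_A$ is invertible at every critical point. Then $\fC_\pi$ is finite. Distances in $\mathcal B$ are measured in $L^2$.

\begin{lemma}\label{lem:nondeg}
There are nondegenerate perturbations with arbitrarily small gradient. If $\pi$ is nondegenerate, then for some $c>0$,
\begin{equation}\label{eq:gap}
\|\nabla\cL_\pi(A)\|_{L^2}\ge c\min\{1,\dist(A,\fC_\pi)\}.
\end{equation}
A sequence along which the left side tends to zero approaches $\fC_\pi$ in $L^2_1$, modulo gauge.
\end{lemma}

\begin{proof}
There are finitely many central connections, and they are critical for every $\pi$. Make each of them nondegenerate by adding a small square whose Hessian is positive on the kernel. By Lemma \ref{lem:plenty}(i) and the Sard--Smale theorem, a further perturbation makes the abelian critical points nondegenerate within the reducible locus. There are then finitely many of them. Add small squares to make them nondegenerate in the normal directions, and finally apply Sard--Smale to the irreducibles.

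Suppose $\nabla\cL_\pi(A_j)\to0$ in $L^2$. By Uhlenbeck's theorem, a subsequence converges modulo gauge to a critical point $A$, weakly in $L^2_1$ and strongly in $L^4$. In Coulomb gauge, $A_j=A+a_j$ and $\nabla\cL_\pi(A_j)=Ha_j+O(\|a_j\|_{L^4}^2)$, where $H$ is the Hessian. Thus $\|a_j\|_{L^2_1}\le C\|\nabla\cL_\pi(A_j)\|_{L^2}$ for large $j$, which gives the remaining claims.
\end{proof}

Let $\ind_\pi(A)$ be the number of non-positive eigenvalues of the extended Hessian \cite[Section 3.1]{DME}, counted by spectral flow from a fixed operator. When $w=\varnothing$, we normalize it to be $3b_1(Y)$ at the unperturbed trivial connection. This normalization does not depend on the metric, and it supplies the absolute grading.

A generator of the components of the gauge group changes $\ind_\pi$ by $8$. So for a universal constant $\kappa>0$, the \emph{height}
\[\hgt_\pi(A)=\ind_\pi(A)-\kappa\cL_\pi(A)\]
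is gauge invariant.

\subsection{The ASD equations on 4-manifolds}

\emph{Data} $\bW$ on a cobordism $(W,c)$ consist of a metric with cylindrical ends and a perturbation of the ASD equation. On the ends, the equation is the gradient flow of $\cL_\pi$ and $\cL_{\pi'}$. On the compact part, the perturbation is the self-dual part of a sum of terms of two kinds: cut-off gradient terms on product regions, and the interior holonomy perturbations of \cite{K}. Any two choices of data with the same ends are joined by a path.

The moduli space of framed instantons in a class $z$ from $\gamma$ to $\gamma'$ has expected dimension $\dim\gamma+\wt i(z)$. The framed index $\wt i$ is additive, and on a cylinder it is the drop in $\ind$. Let $\mathcal E(z)$ be the Chern--Weil integral, normalized to be the drop in $CS$ on a cylinder, plus $\pi(\gamma)-\pi'(\gamma')$. Then
\begin{equation}\label{eq:index}
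\wt i(z)=\kappa\,\mathcal E(z)+\hgt_\pi(\gamma)-\hgt_{\pi'}(\gamma')+C_W,
\end{equation}
with $C_W$ independent of $z$, of the perturbations and of the interior metric. Indeed, both sides change by the same amount when a path of connections and perturbations is attached to an end.

A nondegenerate $\pi$ is \emph{regular} if every trajectory with $\wt i\le7$ is cut out transversely. Data with regular ends are \emph{regular} if every instanton with $\wt i\le7$ is cut out transversely. For paths of data we ask the same of the parametrized equation.

\begin{theorem}[\cite{M}, {\cite[Sections 3--4]{DME}}]\label{thm:package}
\leavevmode
\begin{enumerate}
\item[(i)] A regular perturbation defines the dg-module $\wt C(Y,w,\pi)$.
\item[(ii)] Regular data $\bW$, with a homology orientation and a path between basepoints, define an equivariant chain map. We denote the induced map by $I^\bullet(\bW)$. Product data induce the identity.
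\item[(iii)] Regular data joined by a regular path induce equivariantly homotopic maps.
\item[(iv)] Regular data $\bW_1$ and $\bW_2$, joined along a sufficiently long neck, give regular data inducing $I^\bullet(\bW_2)I^\bullet(\bW_1)$.
\end{enumerate}
\end{theorem}

The references state this for pairs which are admissible or have $b_1=0$. That hypothesis serves to enumerate the reducibles and to find regular perturbations. Once regularity is given, the gluing and orientation theory uses only nondegeneracy of the limits and the estimates of Lemma \ref{lem:tame}; see also \cite[Chapters 4--5]{Don} and \cite{AB}.

Compactness is an index count which does not involve $b_1$. By equivariance, a regular moduli space is a fiber bundle over $\gamma$ with fibers of dimension $\wt i$. So every nonconstant trajectory has $\wt i\ge1$, every instanton for regular data has $\wt i\ge0$, and every instanton in a regular path has $\wt i\geq-1$. The constructions use only moduli spaces with $\wt i\le5$, and a bubble lowers $\wt i$ by $8$. Thus no bubbles occur, and all pieces of a broken limit are regular.

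We will use unique continuation along cylinders \cite[Chapter 7]{KM1}, which applies because $\nabla\pi$ is Lipschitz in $L^2$. In particular, the stabilizer is constant along a solution of a time-dependent gradient flow.

\subsection{Reducibles and regularity}

The \emph{class} of a reducible connection on $L_1\oplus L_2$ is the unordered pair $\{c_1(L_1),c_1(L_2)\}$. It is a \emph{torsion class} if $L=L_1\otimes L_2^{-1}$ has torsion Chern class. There are finitely many torsion classes. If $\nabla\pi$ is small, every reducible critical point has small curvature and so lies in one of them.

Fix a torsion class. The extended Hessian of a split connection is the sum of a real diagonal part and a complex off-diagonal part. Let $t$ and $n$ be the real numbers of non-positive eigenvalues of these two parts. We count them by spectral flow from the unperturbed operators at a flat connection in the class, which we take to be central if possible.

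Around a loop of split connections, the spectral flows and the change in $CS$ are multiples of the square of a Chern class on $S^1\times Y$. This square vanishes because $c_1(L)$ is torsion. Exchanging $L_1$ and $L_2$ conjugates the operators. Thus $t$, $n$ and, up to a constant, $CS$ are single-valued on the class, and
\begin{equation}\label{eq:height}
\hgt_\pi=t+n-\kappa\cL_\pi+\text{const}.
\end{equation}
At a central connection the off-diagonal operator is the complexification of the diagonal one, so $n=2t$. For a reducible critical orbit, put
\[e=n-t,\qquad e^+=\begin{cases}e&\text{if the orbit is abelian,}\\e-2&\text{if it is central.}\end{cases}\]
Central orbits have $e=t$.

Consider an abelian solution on the cylinder from $\gamma$ to $\gamma'$. Its deformation complex is the sum of a tangential part of index $\Delta t=t(\gamma)-t(\gamma')$ and a complex linear normal part of real index
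\begin{equation}\label{eq:N}
N=n(\gamma)-n(\gamma')-(\dim\Gamma_\gamma-1)=\Delta t+e^+(\gamma)-e(\gamma').
\end{equation}

\begin{lemma}\label{lem:transv}
Let $\pi$ be nondegenerate. There are arbitrarily small series $\eta$, with every term vanishing near $\fC_\pi$, such that $\pi+\eta$ has the same critical orbits and Hessians as $\pi$, and its nonconstant trajectories satisfy the following.
\begin{enumerate}
\item[(a)] Irreducible solutions are regular, and abelian solutions are tangentially regular.
\item[(b)] Abelian solutions in a torsion class with $N\ge\max\{0,\Delta t-1\}$ are regular.
\end{enumerate}
Next let $\pi_s$ be a homotopy between nondegenerate perturbations, constant outside $[0,1]$. Let $Z$ be a finite set of orbits which are critical for every $\pi_s$, including the central ones. Then (a) and (b) hold for all solutions other than the constants in $Z$, after adding an arbitrarily small series $\eta_s$ whose terms are supported in $0<s<1$ and vanish near $Z$.
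\end{lemma}

\begin{proof}
Use the Banach space spanned by a dense sequence of permitted terms. Small $\eta$ do not change the critical set, by \eqref{eq:gap} and the Lipschitz bound on $\nabla\eta$. By unique continuation, the solutions in question never meet $\fC_\pi$, respectively $Z$, and a nonconstant trajectory is embedded in $\mathcal B$. Claim (a) is then the usual argument \cite[Section 5.5]{Don}, applied in each stratum using Lemma \ref{lem:plenty}(i).

For (b), let $A(s)$ be an abelian solution, and let $H^1,H^2$ be the cohomology of its normal complex. Represent $H^1$ in temporal gauge by solutions of $\dot a=-\Hess(a)$. Represent $H^2$ by decaying solutions of $\dot b=\Hess(b)$ with $d_{A(s)}^*b=0$. The pairing $\langle a(s),b(s)\rangle$ is constant, so it is zero. Fix $s_0\in(0,1)$. By unique continuation, evaluation at $s_0$ and projection to the slice embed $H^1$ and $H^2$ in $K^\nu_{A(s_0)}$, and their images are orthogonal. Every complex linear map $H^1\to H^2$ is therefore a block of a Hermitian form on their sum. By Lemma \ref{lem:plenty}(ii), this form is the Hessian of a linear combination $q$ of squares.

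Choose a cutoff $\chi$ which vanishes near $\fC_\pi$, respectively $Z$, and whose restriction to the solution approximates a delta function at $s_0$. For a trajectory, Lemma \ref{lem:plenty}(i) provides an elementary perturbation with this property. For a homotopy we may also use a function of $s$. Since $q$ and $dq$ vanish at reducibles, adding $\chi q$ leaves $A(s)$ a solution. It varies the normal operator by the pairing $\int\chi\langle\Hess q(a),b\rangle\,ds$. These variations are dense in $\Hom_\C(H^1,H^2)$, so they span it.

In the universal space of abelian solutions, the locus where $\dim_\C H^2=m\geq1$ is thus a submanifold of codimension $m(2m+N)\ge N+2>\Delta t$. By Sard--Smale it misses the generic fiber.
\end{proof}

The next definition ensures the inequality in (b). Its last two conditions make it stable under the bifurcations of the next section.

\begin{definition}\label{def:ordered}
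A nondegenerate perturbation is \emph{ordered} if all reducible critical orbits lie in torsion classes and the following hold in each class, where $k$ is the largest value of $e$ in the class.
\begin{enumerate}
\item[(O1)] If $t(\gamma)>t(\gamma')$, then $e^+(\gamma)\ge e(\gamma')-1$.
\item[(O2)] Every abelian orbit has $e\ge k-2$.
\item[(O3)] If the class contains a central orbit, then every orbit has $e\le t$.
\end{enumerate}
An orbit is \emph{leading} if it has $e=k$ and has the least $t$ among such orbits in its class.
\end{definition}

The regular perturbations of \cite{DME} have at most one critical orbit in each class, so they are ordered.

\begin{lemma}\label{lem:ordered}
An ordered perturbation can be made regular by an arbitrarily small $\eta$ as in Lemma \ref{lem:transv}. If $\pi$ is regular and ordered, every nonconstant reducible trajectory has $\Delta t\geq1$.
\end{lemma}

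\begin{proof}
A nonconstant tangentially regular trajectory has $\Delta t\ge1$. Then (O1) and \eqref{eq:N} give $N\ge\Delta t-1$, which proves the first claim. For the second, suppose $\Delta t\le0$. We have $e(\gamma)-e(\gamma')\le2$, by (O2) if $\gamma'$ is abelian and by (O3) if it is central. Hence $\wt i=2\Delta t+e(\gamma)-e(\gamma')\le2$. The trajectory is therefore regular, and so it is constant.
\end{proof}

\section{Bifurcations and continuation maps}\label{sec:bif}

\subsection{Lowering the index of a reducible}

Let $\pi$ be nondegenerate, and let $\alpha$ be a reducible critical orbit in a torsion class. Write $H$ for its Hessian on $K=K_\alpha$. Put $d=2$ if $\alpha$ is abelian and $d=3$ if it is central. The irreducible summands of $K^\nu_\alpha$ have real dimension $d$.

\begin{lemma}\label{lem:crossing}
There is an elementary perturbation $q\ge0$ which vanishes at $\alpha$ and at no other critical orbit, and whose Hessian $Q$ at $\alpha$ has the following property. For $\lambda\in[0,1]$, the operator $H+\lambda Q$ is singular at exactly one value $\lambda_0\in(0,1)$. Its kernel $V$ there is an irreducible summand of $K^\nu_\alpha$, on which $Q$ is positive definite.
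\end{lemma}

\begin{proof}
The negative spectral subspace of $H$ on $K^\nu_\alpha$ is infinite-dimensional. So it contains a vector $v\neq0$ orthogonal to the common kernel in Lemma \ref{lem:plenty}(iii), and $\langle H^{-1}v,v\rangle<0$. Squares are closed under addition, so $v$ is a limit of vectors in the ranges of the operators $Q^{1/2}$, where $Q$ runs over the Hessians of squares. For some $Q$, the compact self-adjoint operator $Q^{1/2}H^{-1}Q^{1/2}$ therefore has a negative eigenvalue.

Now $H+\lambda Q$ is singular exactly when $-1/\lambda$ is an eigenvalue of this operator. Let $\lambda_0$ be the least positive singular value, and $V$ the kernel there. Since $H$ is invertible, $V\subset K^\nu_\alpha$ and $Q|_V>0$.

If $V$ is reducible, Lemma \ref{lem:plenty}(ii) gives a square whose Hessian $Q_1$ is not proportional to $Q$ on $V$. Replace $Q$ by $Q+\epsilon Q_1$. The singular value $\lambda_0$ splits into values $\lambda_0(1-\epsilon m_i)+o(\epsilon)$, where the $m_i$ are the eigenvalues of $Q_1|_V$ relative to $Q|_V$. So the first kernel becomes smaller, and after finitely many steps it is irreducible. Rescale to place only this singular value in $[0,1]$. Finally, add a non-negative elementary perturbation which vanishes near $\alpha$ and is positive at the other critical orbits.
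\end{proof}

Choose a smooth function $\phi$ on $[0,\infty)$ with $\phi'(0)=1$, with $\phi''<0$ on $[0,1)$, and with $\phi=0$ on $[1,\infty)$. Set
\[f_\epsilon=\epsilon^2\phi(q/\epsilon^2).\]
As $q\ge0$ has Lipschitz gradient, $\|\nabla q\|_{L^2}^2\le Cq$. Consequently
\begin{equation}\label{eq:small}
|f_\epsilon|\le\epsilon^2,\qquad\|\nabla f_\epsilon\|_{L^2}\le C\epsilon.
\end{equation}
For small $\epsilon$, the function $f_\epsilon$ vanishes on a fixed neighborhood of every critical orbit except $\alpha$. We write $\bar\alpha$ for $\alpha$ regarded as a critical orbit of $\pi+f_\epsilon$.

\begin{prop}\label{prop:pitchfork}
For small $\epsilon$, the perturbation $\pi+f_\epsilon$ is nondegenerate. It has the critical orbits of $\pi$ and exactly one more, $S$, which tends to $\alpha$ as $\epsilon\to0$. For nearby representatives,
\[\ind(\bar\alpha)=\ind(\alpha)-d,\qquad\ind(S)=\ind(\bar\alpha)+1.\]
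If $\alpha$ is abelian, then $S$ is irreducible, $t(\bar\alpha)=t(\alpha)$ and $e(\bar\alpha)=e(\alpha)-2$. If $\alpha$ is central with $t(\alpha)=k$, then $S$ is abelian and
\[(t,e)(\bar\alpha)=(k-1,k-1),\qquad(t,e)(S)=(k,k-2).\]
\end{prop}

\begin{proof}
By \eqref{eq:gap} and \eqref{eq:small}, new critical points lie near $\alpha$. Such a point $A$ is critical for $\cL_\pi+\lambda q$ with $\lambda=\phi'(q(A)/\epsilon^2)\in[0,1]$. By elliptic regularity, it can be moved into any given neighborhood of $\alpha$ in the slice $\alpha+K$ once $\epsilon$ is small.

For $\lambda$ away from $\lambda_0$, the only critical point of $\cL_\pi+\lambda q$ near $\alpha$ is $\alpha$ itself. Near $\lambda_0$, apply Lyapunov--Schmidt reduction to $V$. The stabilizer is transitive on the spheres of $V$, so the reduced function is a smooth function of $\lambda$ and $r=|v|^2$. Its mixed second derivative is positive because $Q|_V>0$. The critical orbits other than $\alpha$ therefore form a single curve, parametrized by $r>0$. Along this curve $\lambda$ and $q$ are smooth up to $r=0$, where $dq/dr>0$. Thus $\lambda=\Lambda(q)$ for a smooth function $\Lambda$ with $\Lambda(0)=\lambda_0$.

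Writing $q=\epsilon^2u$, we must solve $\phi'(u)=\Lambda(\epsilon^2u)$. For small $\epsilon$ there is exactly one solution, and it tends to the point $u_0$ where $\phi'(u_0)=\lambda_0$. This gives $S$, whose stabilizer is that of a nonzero vector of $V$.

The Hessian at $\bar\alpha$ is $H+Q$, which has $d$ fewer negative eigenvalues than $H$. Represent $S$ by $\alpha+\epsilon v_0+o(\epsilon)$ with $0\neq v_0\in V$. As $\epsilon\to0$, its Hessian on $K$ converges to
\[H+\lambda_0Q-m\,Qv_0\otimes Qv_0,\qquad m=-\phi''(u_0)>0.\]
Pairing with $v_0$ shows that, for every $m>0$, the kernel of this operator is $V\cap(Qv_0)^\perp$. This is the tangent space to the $\Gamma_\alpha$-orbit of $v_0$, so $S$ is nondegenerate. As $m$ increases from zero, exactly one eigenvalue becomes negative. This gives the formulas for $\ind$. The same count on the diagonal part gives those for $t$, and hence for $e$.
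\end{proof}

We call the passage from $\pi$ to $\pi+f_\epsilon$ a \emph{bifurcation at $\alpha$}.

\begin{lemma}\label{lem:combin}
Every pair $(Y,w)$ has a regular ordered perturbation. A bifurcation at a leading orbit of an ordered perturbation is ordered.
\end{lemma}

\begin{proof}
Start with a nondegenerate perturbation with small gradient. In each class, choose $k$ smaller than all values of $t$ and $e$. Bifurcate each central orbit until it has $t=k$. The abelian orbits so created have $t>k$ and $e\geq k-1$. Then bifurcate each abelian orbit until $e\in\{k-1,k\}$. All abelian orbits now have $t>k$, and (O1)--(O3) are immediate. Apply Lemma \ref{lem:ordered}.

Now let $\alpha$ be leading, with $e(\alpha)=k$. Proposition \ref{prop:pitchfork} shows that (O2) and (O3) persist. We check (O1) for pairs involving $\bar\alpha$ or $S$.

Suppose $\alpha$ is abelian. Lowering $e(\gamma')$ preserves the inequality. If $\gamma=\bar\alpha$, then $e^+(\gamma)=k-2$, while $e(\gamma')\le k-1$ because $\alpha$ is leading.

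Suppose $\alpha$ is central, so that $t(\alpha)=k$. Both $S$ and $\bar\alpha$ have $e^+=t-2$, so (O3) gives the inequality when $\gamma$ is one of them. If $\gamma'$ is one of them, then $e(\gamma')\le k-1$ and $t(\gamma)\ge k$. In this case $e^+(\gamma)\ge k-2$, by (O2) if $\gamma$ is abelian and by $e^+=t-2$ if it is central.
\end{proof}

\subsection{Regular continuation maps}

A family $\pi_s$, constant for large positive and for large negative $s$, is \emph{$\delta$-close to $\pi$} if each of
\[\sup|\pi_s-\pi|,\qquad\sup\|\nabla(\pi_s-\pi)\|_{L^2},\qquad\int\sup|\partial_s\pi_s|\,ds\]
is at most $\delta$. A solution of $\dot A=-\nabla\cL_{\pi_s}(A)$ from $\gamma$ to $\gamma'$ satisfies
\begin{equation}\label{eq:energy}
\int\|\dot A\|^2\,ds=\cL_{\pi_{-\infty}}(\gamma)-\cL_{\pi_{+\infty}}(\gamma')+\int(\partial_s\pi_s)(A(s))\,ds.
\end{equation}
Here the limits are taken in $\mathcal A$. For small $\delta$, Lemma \ref{lem:nondeg} shows that they are close to critical points $\hat\gamma$, $\hat\gamma'$ of $\cL_\pi$.

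\begin{lemma}\label{lem:local}
Let $\pi$ be regular and ordered, and let $r>0$. For small $\delta$, every such solution has the following properties.
\begin{enumerate}
\item[(i)] We have $\cL_\pi(\hat\gamma)\ge\cL_\pi(\hat\gamma')$. If equality holds, then $\hat\gamma=\hat\gamma'$ in $\mathcal B$ and the solution stays within distance $r$ of this point. We then call the solution \emph{local}.
\item[(ii)] A reducible solution is either local or has $t(\hat\gamma)>t(\hat\gamma')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $r$ small. The right side of \eqref{eq:energy} is $\cL_\pi(\hat\gamma)-\cL_\pi(\hat\gamma')+o(1)$ as $\delta\to0$, and the critical values are discrete. This gives the inequality. By \eqref{eq:gap}, moving from distance $r/2$ to distance $r$ from $\fC_\pi$ costs energy at least $(r/2)(cr/2-\delta)$. This proves (i).

Suppose (ii) fails along a sequence $\delta\to0$, with fixed $\hat\gamma,\hat\gamma'\in\fC_\pi$. The energies are bounded, since $CS$ is single-valued on the class. The equation for split connections is a linear elliptic equation with a right side bounded in $L^2$. In Coulomb gauge the solutions are therefore locally bounded in $L^2_1$, and so precompact in $C^0_{\rm loc}(\R;L^2)$ modulo gauge. By \eqref{eq:gap} and the energy bound, a subsequence converges to a broken reducible trajectory of $\pi$ from $\hat\gamma$ to $\hat\gamma'$. By Lemma \ref{lem:ordered}, either $t(\hat\gamma)>t(\hat\gamma')$ or $\hat\gamma=\hat\gamma'$. In the second case equality holds in (i). Both alternatives are contradictions.
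\end{proof}

Let $\pi$ be regular and ordered, with leading orbit $\alpha$. Fix a nondecreasing $\beta$ with $\beta=0$ for $s\le0$ and $\beta=1$ for $s\ge1$, and put
\begin{equation}\label{eq:homotopy}
\pi'=\pi+f_\epsilon+\eta,\qquad\pi_s=\pi+\beta(s)(f_\epsilon+\eta)+\eta_s.
\end{equation}
We first fix a small $r$ and the corresponding $\delta$, then choose $\epsilon$, and then take $\eta$ and $\eta_s$ very small. By Lemmas \ref{lem:ordered} and \ref{lem:combin}, we may choose $\eta$ to make $\pi'$ regular and ordered. We choose $\eta_s$ by Lemma \ref{lem:transv} with $Z=\fC_\pi$.

\begin{prop}\label{prop:regular}
The homotopy \eqref{eq:homotopy} is regular, and can be made arbitrarily close to $\pi$. The only local solution at an orbit $\gamma\ne\alpha$ is the constant one.
\end{prop}

\begin{proof}
Closeness follows from \eqref{eq:small}. On the $r$-neighborhood of $\gamma\ne\alpha$ we have $f_\epsilon=0$. There $\pi_s-\pi$ and $\partial_s\pi_s$ vanish to first order at $\gamma$, and their Hessians are bounded by some $\delta'$ which we may take as small as we wish. For a local solution, put $D(s)=\dist(A(s),\gamma)$. Then \eqref{eq:gap} and \eqref{eq:energy} give
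\[(c-\delta')^2\int D^2\le\int\|\dot A\|^2\le\delta'\int D^2,\]
so $D=0$.

At a constant solution, the linearization on the slice is $\partial_s+H_s$. Here $H_s=H+\beta(s)Q$ at $\alpha$, and $H_s$ is constant at the other orbits, where we set $Q=0$. A cokernel element is a decaying solution of $\dot b=H_sb$, and
\[\frac{d}{ds}\langle H_sb,b\rangle=2\|H_sb\|^2+\beta'\langle Qb,b\rangle.\]
Integration gives $H_sb=0$, so $b=0$. Thus the constant solutions are regular.

It remains to check that $N\ge\max\{0,\Delta t-1\}$ for a nonconstant abelian solution from $\gamma$ to $\gamma'$. If it is not local, then $t(\gamma)>t(\hat\gamma')\ge t(\gamma')$. By (O1), $e^+(\gamma)\ge e(\hat\gamma')-1\ge e(\gamma')-1$, which suffices by \eqref{eq:N}. If it is local, then $\gamma=\alpha$. For abelian $\alpha$ we have $(\Delta t,N)=(0,2)$. For central $\alpha$ we have $(\Delta t,N)=(1,0)$ if $\gamma'=\bar\alpha$, and $(0,0)$ if $\gamma'=S$.
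\end{proof}

\subsection{Invariance under bifurcation}

\begin{theorem}\label{thm:step}
The homotopy \eqref{eq:homotopy} induces isomorphisms $I^\bullet(Y,w,\pi)\to I^\bullet(Y,w,\pi')$.
\end{theorem}

\begin{proof}
Filter both complexes by assigning the level $\cL_\pi(\hat\gamma)$ to the summand $C_*(\gamma)$. By Lemma \ref{lem:local}(i), the differentials and the continuation map preserve these filtrations, and only local solutions contribute to the associated graded maps. At $\gamma\ne\alpha$, the graded map is the identity of $C_*(\gamma)$, by Proposition \ref{prop:regular}. By Lemma \ref{lem:gr}, it suffices to show that the remaining piece
\begin{equation}\label{eq:cone}
C_*(\alpha)\longrightarrow\mathsf K=\operatorname{Cone}\big(C_*(S)\to C_*(\bar\alpha)\big)
\end{equation}
is a quasi-isomorphism over $\Z$.

All moduli spaces below consist of local solutions. The continuation space $M(\alpha,S)$ and the space $\breve M(S,\bar\alpha)$ of unparametrized trajectories both have the dimension of $S$. They map equivariantly to $S$, so they are finite unions of copies of $S$. Let $a$ and $b$ be their degrees over $S$. The compactified space $M^+(\alpha,\bar\alpha)$ has boundary $M(\alpha,S)\times_S\breve M(S,\bar\alpha)$.

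\smallskip
\emph{The fixed point theory.} Let $T\subset G$ be a circle fixing a point $p\in\alpha$. The $T$-fixed part of $\wt{\mathcal B}$ is a space of $U(1)$-connections modulo gauge. The fixed sets of our moduli spaces are the regular moduli spaces of ordinary Floer theory on this space. The determinant line at a fixed point is the product of the tangential determinant line and that of a complex operator. So our orientations induce coherent orientations in the $U(1)$ theory, the normal directions being given their complex orientations.

Lemma \ref{lem:local}(i) holds in the $U(1)$ theory with the same proof. The solutions near $p$ therefore define local Floer complexes for $\pi$ and $\pi'$, and a local continuation map. This map is a chain homotopy equivalence, by Floer's argument using the reversed homotopy. Indeed, the reversed homotopy and the homotopies of homotopies remain close to $\pi$. They can be made regular by perturbations of the $U(1)$ problem, which need not extend to $\mathcal A$.

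\smallskip
\emph{The central case.} Here $S\cong S^2$ has two fixed points $S_\pm$. The local $U(1)$ complex for $\pi$ is $\Z$. For $\pi'$ it is $\Z\langle S_+,S_-\rangle\to\Z\langle\bar\alpha\rangle$. Computing the degrees $a$ and $b$ at the points $S_\pm$ shows that the differential has entries $(\pm b,\pm b)$, and that the continuation map has entries $(\pm a,\pm a)$. Since this map is a quasi-isomorphism, $|a|=|b|=1$.

The map $H_0(S)\to H_0(\bar\alpha)$ is multiplication by $\pm b$, so $H(\mathsf K)=H_2(S)$. The generator of $H_0(\alpha)$ is sent to $\pm a[S]$, as required.

\smallskip
\emph{The abelian case.} Here $S\cong G$. The fiber $\Sigma$ of $M^+(\alpha,\bar\alpha)$ over $p$ is a compact oriented surface, on which $T$ acts freely away from finitely many fixed points. These are the local $U(1)$ solutions. They all end at the point $\bar p\in\bar\alpha$ corresponding to $p$, and their signed count is $\pm1$. The boundary circles of $\Sigma$ have signed count $\pm ab$. Together these form the boundary of the oriented 1-manifold $\Sigma/T$. Hence $|a|=|b|=1$.

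Grade \eqref{eq:cone} so that $p$ has degree zero. As $b=\pm1$, the only homology of $\mathsf K$ is given by
\[H_2(\mathsf K)=H_3(S),\qquad0\to H_2(\bar\alpha)\to H_0(\mathsf K)\to H_1(S)\cong\Z/2\to0.\]
The class $[\alpha]$ is sent to the generator $\pm a[S]$. We must show that the image of $p$ generates $H_0(\mathsf K)$.

The components of $\breve M(S,\bar\alpha)$ give equivariant maps $r_j:S\to\bar\alpha$ with signs $\epsilon_j$. The image of $p$ is a cycle $(\sigma,\Sigma)$, where $\sigma$ is a signed union of $T$-orbits in $S$. We choose signs so that $\partial\Sigma=\sum\epsilon_jr_j(\sigma)$. We may compute with piecewise smooth chains, after smoothing the equivariant map $\Sigma\to\bar\alpha$ relative to its boundary and fixed points.

Let $\omega$ be the invariant form of total area one on $\bar\alpha$. Let $\vartheta_j$ be the invariant 1-form on $S$ with $d\vartheta_j=r_j^*\omega$. By Stokes' theorem,
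\[J(\sigma',\Sigma')=\int_{\Sigma'}\omega-\sum_j\epsilon_j\int_{\sigma'}\vartheta_j\]
defines a homomorphism $H_0(\mathsf K)\to\R$. It maps $H_2(\bar\alpha)$ isomorphically onto $\Z$.

Let $\xi$ generate $T=\R/\Z$, and let $h:\bar\alpha\to[-\frac12,\frac12]$ be the height function with $dh=-\iota_\xi\omega$. Then $\vartheta_j(\xi)=r_j^*h$, because both sides have the same differential and mean zero. The integral $\int_\Sigma\omega=\int_{\Sigma/T}dh$ is the signed sum of the values of $h$ on $\partial(\Sigma/T)$. The boundary circles contribute $\sum\epsilon_j\int_\sigma\vartheta_j$, and the fixed points contribute $\pm h(\bar p)$. Thus $J(\sigma,\Sigma)=\pm\frac12$. Since $H_2(\bar\alpha)$ has index two in $H_0(\mathsf K)$, the map $J$ is an isomorphism onto $\frac12\Z$, and $(\sigma,\Sigma)$ is a generator.
\end{proof}

\section{Functoriality of equivariant instanton homology}\label{sec:functor}

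\subsection{Towers of perturbations}

\begin{definition}
A \emph{tower} over $\pi$ is a sequence of regular perturbations $\pi=\pi_0,\pi_1,\dots$, with regular homotopies from $\pi_j$ to $\pi_{j+1}$, such that:
\begin{enumerate}
\item[(i)] the $j$th homotopy is $2^{-j-1}$-close to $\pi_j$ and induces isomorphisms on $I^\bullet$;
\item[(ii)] the largest height of a reducible critical orbit of $\pi_j$ tends to $-\infty$.
\end{enumerate}
We write $\Phi_j:I^\bullet(Y,w,\pi)\to I^\bullet(Y,w,\pi_j)$ for the composite isomorphism.
\end{definition}

\begin{prop}\label{prop:tower}
Every regular ordered perturbation has a tower.
\end{prop}

\begin{proof}
If there are no reducible critical orbits, use the constant sequence. Otherwise run cyclically through the classes, each time applying \eqref{eq:homotopy} at a leading orbit. Proposition \ref{prop:regular} and Theorem \ref{thm:step} give (i).

Each step removes one orbit with maximal $e$ from its class, and replaces it by orbits with smaller $e$ and no larger $t$. So $\max e\to-\infty$, while $t$ is bounded above. The perturbations and their gradients are uniformly bounded. This bounds the curvatures of the reducible critical points in $L^2$, and hence the values of $\cL_{\pi_j}$ on them. Since $t+n=2t+e$, condition (ii) follows from \eqref{eq:height}.
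\end{proof}

By Theorem \ref{thm:package}(iv), the map $\Phi_j$ is induced by regular data on the cylinder. A tail of a tower is again a tower.

\subsection{Cobordism maps}

Fix a morphism $(W,c):(Y,w)\to(Y',w')$, a regular perturbation $\pi$ on $Y$, and a tower over $\pi'$ on $Y'$. Let $\bW$ be data from $\pi$ to $\pi'$, not necessarily regular. Write $\bW^j$ for data obtained by inserting the first $j$ homotopies of the tower along the outgoing end, with necks of any lengths.

\begin{lemma}\label{lem:nored}
Let $\bW$ range over a path of data. For all large $j$ and all neck lengths, $\bW^j$ has no reducible instanton with $\wt i\le7$. This remains true after adding a perturbation of $L^2$ norm at most one on the compact part of $\bW$.
\end{lemma}

\begin{proof}
On the compact part of $\bW$, the self-dual curvature of an instanton is uniformly bounded in $L^2$. So the Chern--Weil integral over that part is bounded below. On the ends, \eqref{eq:energy} shows that the perturbed functional rises by at most $\sum2^{-j-1}=1$. The boundary terms are bounded by $\sup|\pi|+\sup|\pi'|$. Thus $\mathcal E\ge-C$, with $C$ independent of $j$ and of the neck lengths. A reducible instanton has a reducible limit $\gamma'$ on $Y'$, and \eqref{eq:index} gives
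\[\wt i\ge-C'-\hgt_{\pi'_j}(\gamma').\]
The right side tends to infinity, uniformly in $\gamma'$.
\end{proof}

\begin{prop}\label{prop:key}
For large $j$, there are regular data on $(W,c)$ from $\pi$ to $\pi'_j$. For every $j$, any two such choices induce the same map on $I^\bullet$.
\end{prop}

\begin{proof}
Take $j$ as in Lemma \ref{lem:nored}. An instanton for $\bW^j$ with $\wt i\le7$ is irreducible. By unique continuation along the ends, its restriction to the compact part of $\bW$ is irreducible, and a nonzero cokernel element has nonzero restriction there. Small interior holonomy perturbations therefore make all these instantons regular \cite{K}. The same argument makes a path of such data regular, relative to regular endpoints. This proves existence.

For uniqueness, pass to a tail of the tower, so that the given regular data $\bW_0$ and $\bW_1$ end at $\pi'$. Join them by a path $\bW_\tau$, and choose $j$ for this path by Lemma \ref{lem:nored}. By Theorem \ref{thm:package}(iv), we can choose the necks so that $\bW_0^j$ and $\bW_1^j$ are regular and induce $\Phi'_jI^\bullet(\bW_0)$ and $\Phi'_jI^\bullet(\bW_1)$. The path $\bW^j_\tau$ can be made regular as above. So these two maps agree, and $\Phi'_j$ is invertible.
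\end{proof}

Choose regular data $\bV$ from $\pi$ to some $\pi'_j$, and define
\begin{equation}\label{eq:def}
I^\bullet(W,c)=(\Phi'_j)^{-1}I^\bullet(\bV):I^\bullet(Y,w,\pi)\to I^\bullet(Y',w',\pi').
\end{equation}
By Proposition \ref{prop:key}, this does not depend on $\bV$. It does not depend on $j$, because $\bV$ can be followed by the next homotopy of the tower. In particular, if $\bW$ is regular from $\pi$ to $\pi'$, then
\begin{equation}\label{eq:agree}
I^\bullet(W,c)=I^\bullet(\bW).
\end{equation}

\subsection{Composites and invariance}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Consider the category whose objects are based pairs equipped with a metric, a regular ordered perturbation and a tower, and whose morphisms are those of $\mathsf{Cob}_{3+1}^{\rm all}$. Every pair admits these choices, by Lemma \ref{lem:combin} and Proposition \ref{prop:tower}. We claim that \eqref{eq:def} is a functor on this category. Identities are preserved, by \eqref{eq:agree}.

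Let $W_1$ and $W_2$ be composable, with perturbations $\pi,\pi',\pi''$. First choose regular data $\bV_1$ on $W_1$ from $\pi$ to some $\pi'_j$. Then choose regular data $\bV_2$ on $W_2$ from $\pi'_j$ to some $\pi''_k$. Preceding $\bV_2$ by the first $j$ homotopies of the middle tower gives regular data on $W_2$ starting at $\pi'$. Joining $\bV_1$ to $\bV_2$ gives regular data on the composite. Hence
\begin{align*}
I^\bullet(W_2)\,I^\bullet(W_1)&=\big((\Phi''_k)^{-1}I^\bullet(\bV_2)\Phi'_j\big)\big((\Phi'_j)^{-1}I^\bullet(\bV_1)\big)\\
&=(\Phi''_k)^{-1}I^\bullet(\bV_2)I^\bullet(\bV_1)=I^\bullet(W_2\circ W_1).
\end{align*}

It follows that product cobordisms give a transitive system of isomorphisms between the groups for different choices on $(Y,w)$. They preserve the absolute grading when $w=\varnothing$. We define $I^\bullet(Y,w;R)$ by identifying all these groups. Every map used is induced by an equivariant chain map, or is the inverse of such a map. So the module structures and the exact triangle are natural. The triangle consists of module maps by Proposition \ref{prop:module}.

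It remains to compare with \cite{DME}. The regular perturbations used there are ordered, and their groups are identified by regular continuation maps. By \eqref{eq:agree}, the two theories agree on objects, and on every morphism whose map in \cite{DME} can be defined by regular data. By \cite[Sections 3.5 and 6.1]{DME}, this covers all of $\mathsf{Cob}^{w,-}_{3+1}$ with one exception. The exception consists of cobordisms between rational homology spheres with $b_1(W)=b^+(W)=0$ which carry a pseudocentral instanton, that is, a flat abelian connection which is central on both ends.

Decompose such a $W$ into handles of index $1$, $2$ and $3$. Let $W_1$ consist of the 1-handles and equally many 2-handles which cancel them rationally, and let $W_2$ be the rest. The intermediate manifold $Y_1$ is a rational homology sphere. Each $W_i$ is built from $Y_1$ using only 2- and 3-handles, so $\pi_1(Y_1)\to\pi_1(W_i)$ is onto. A flat connection on $W_i$ which is central on $Y_1$ is therefore central. Thus neither $W_i$ carries a pseudocentral instanton. The two functors agree on each $W_i$, and so on $W$.
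\end{proof}

\section{Irreducible Floer homology}\label{sec:irr}

Let $u=[G]\in\sA$. As in \cite[Section 7.1]{DME}, the subcomplex $u\wt C$ has one generator for each irreducible critical orbit, and its differential counts isolated trajectories. Floer's group $I_*(Y,w,\pi)$ is its homology, shifted down by three. We prove Theorem \ref{intro:limit} for any $w$.

\begin{proof}[Proof of Theorem \ref{intro:limit}]
The algebra $\sA$ acts on $u\wt C$ through its augmentation. So there is a natural map from $u\wt C$ to the cobar construction on $\wt C$. The complex $C^-(M)$ vanishes above the top degree of $M$, so the inverse limit in \eqref{eq:completion} for $I^-$ stabilizes in each degree. The cone $\mathsf Q_j$ of our natural map for $\pi_j$ is thus the union of the cones $\mathsf Q_j(p)$ of the maps $uF_p\to C^-(F_p)$.

Filter $\mathsf Q_j(p)$ by the value of $\cL_{\pi_j}$. This filtration is finite in each degree. An irreducible orbit contributes the cone of the quasi-isomorphism $R[3]\to C^-(\sA)$, which is acyclic. A reducible orbit $\gamma$ contributes only in degrees at most
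\[\ind(\gamma)+2\le\hgt_{\pi_j}(\gamma)+\kappa p+2.\]
So for fixed $m$ and $p$, we have $H_m(\mathsf Q_j(p))=0$ when $j$ is large. By \eqref{eq:energy}, the maps of the tower raise the filtration by at most one in total. Hence $\colim_jH(\mathsf Q_j)=0$. The theorem follows, since the tower induces isomorphisms on $I^-$.
\end{proof}

\appendix
\section{Module structure of the exact triangle}\label{app}

We recall the algebra of \cite[Appendix A]{M} and \cite[Section 5]{Hel}. Let $D=C^-(\sA)$ be the dualizing complex, and form the bar constructions $P=B(\sA,\sA,R)$ and $P'=B(\sA,\sA,D)$. For a right $\sA$-module $M$,
\[C^+(M)=M\otimes_\sA P,\qquad C^{+,\rm tw}(M)=M\otimes_\sA P'.\]
The Tate complex is the cone of a $C^-(R)$-linear norm map $C^{+,\rm tw}(M)\to C^-(M)$. So the triangle formed with $C^{+,\rm tw}$ is always a triangle of modules over $H^{-*}(BG;R)$ \cite[Theorem 5.18]{Hel}.

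The fundamental class gives a quasi-isomorphism $R[3]\to D$. This is Poincar\'e duality for $G$ when $R=\Z$. It holds for any $R$ by base change, as $BG$ has finite type. The resulting map $j:P[3]\to P'$ identifies the twisted theory with $I^+$, and any other such map differs from it by a unit, up to homotopy.

\begin{prop}\label{prop:module}
For every commutative ring $R$, the identification induced by $j$ is $H^{-*}(BG;R)$-linear.
\end{prop}

\begin{proof}
A cocycle representing $x\in H^*(BG;R)$ acts on $P$ and on $P'$ by $\sA$-linear chain maps. As $P$ is semifree, the graded commutator of $j$ and $x$ defines a class
\[\Delta_R(x)\in H\big(\Hom_\sA(P[3],P')\big)\cong\operatorname{Ext}_\sA(R,R)=H^*(BG;R).\]
The map $\Delta_R$ is $R$-linear and natural in $R$. If it vanishes, then $j$ commutes with each $x$ up to an $\sA$-linear homotopy. This homotopy is natural in $M$, so it passes to the completions \eqref{eq:completion}. It therefore suffices to prove that $\Delta_R=0$.

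For $R=\mathbb Q$ and $R=\F_2$, the module property is proved in \cite{M}. Applied to $S^3$, it shows that $\Delta_R(x)$ acts by zero on $H_*(BG;R)$. Over a field this action is faithful, so $\Delta_{\mathbb Q}=0$ and $\Delta_{\F_2}=0$. By linearity, $\Delta_{\F_2[X]}=0$.

All torsion in $H^*(BG;\Z)$ has order two. The cochain complex of $BG$ is therefore equivalent to a sum of complexes $\Z$ and $\Z\xrightarrow{2}\Z$, with finitely many in each degree. Put $R_0=\Z[X]/(2X)$. Checking the two kinds of summand shows that
\[H^*(BG;R_0)\to H^*(BG;\mathbb Q)\oplus H^*(BG;\F_2[X])\]
is injective, so $\Delta_{R_0}=0$. The same decomposition shows that $H^*(BG;R)$ is generated over $R$ by the images of $H^*(BG;R_0)$ under the homomorphisms $R_0\to R$ sending $X$ to an element killed by two. Hence $\Delta_R=0$.
\end{proof}

\end{document}
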